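\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sN}{\mathsf{N}}
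\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{$\QQ$-Fano threefolds from rigid Laurent polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Heuberger constructed $\QQ$-Fano threefolds for 54 period sequences of rigid maximally mutable Laurent polynomials, namely the non-toric ones that come from canonical polytopes and lie in codimension at least 20. We prove a general existence theorem. If a Laurent polynomial $f$ in three variables is determined by the weights and Newton polytopes of its mutations, then its toric variety deforms to a $\QQ$-factorial terminal Fano threefold whose regularised quantum period is the classical period of $f$. There is no restriction on the codimension or on the Fano polytope, and the periods agree to all orders. Apart from $\QQ$-factoriality, the result holds in every dimension.
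\end{abstract}

\section{Introduction}

We prove that Laurent polynomials which are determined by their mutations are mirror to Fano varieties with terminal singularities. The variety is built directly from the mutations, so no ambient space has to be found and no computer search is involved. In particular:
\begin{itemize}
\item the existence theorem of \cite{Heu} extends from codimension $\geq 20$ to every codimension, and from canonical polytopes to all Fano polytopes;
\item the periods agree to all orders, including for the period sequences whose models in \cite{Heu} are Pfaffian;
\item we see why rigidity selects terminal singularities: any worse singularity produces a second polynomial with the same mutations.
\end{itemize}

\subsection*{Outline}

A \emph{$\QQ$-Fano threefold} is a Fano threefold with $\QQ$-factorial terminal singularities. The Fano/Landau--Ginzburg correspondence \cite{CKPT,CHK} predicts that every rigid maximally mutable Laurent polynomial (MMLP) $f$ in three variables has a mirror $\QQ$-Fano threefold $X$. This means two things. The toric variety $X_f$ of the spanning fan of $\Newt f$ should have a $\QQ$-Gorenstein (qG) deformation to $X$, and the regularised quantum period $\widehat G_X$ should equal the classical period $\pi_f$.

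Using Laurent inversion \cite{CKP}, Heuberger constructs a family of $\QQ$-Fano threefolds for each of the 54 non-toric period sequences that arise on canonical polytopes and have codimension at least 20 in the Graded Ring Database. She also constructs 46 families in lower codimension \cite{Heu}. For the complete intersections she compares the first ten terms of the two periods; for the Pfaffians the comparison is left open. Further examples appear in \cite{CHK}, and reflexive polytopes are treated by a computer-assisted classification in \cite{CKPT}. These results proceed one polynomial at a time.

We call $f$ \emph{Newton-rigid} if no other polynomial \emph{follows} it, that is, admits all its iterated mutations with the same weights and with factors having the same Newton polytopes (Definition~\ref{dfn:rigid}). This holds for every polynomial that passes the rigidity test of \cite[\S2]{CHK}. That test is the one used to compute the database of rigid MMLPs from which the polynomials of \cite{Heu} are drawn.

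\begin{thm}\label{thm:three}
Let $f$ be a Newton-rigid Laurent polynomial in three variables. Then $X_f$ has a qG deformation over an irreducible base whose general fibre $X$ is a $\QQ$-Fano threefold, and
\[\widehat G_X=\pi_f.\]
The singularities of $X$ are cyclic quotient points and possibly points of type $A_{1,2}/4$. The qG-deformation class produced by the construction depends only on the mutation class of $f$.
\end{thm}

Here $A_{1,2}/4$ is the point $(x^2+y^2+z^3+u^2=0)/\mu_4(1,3,2,1)$. Theorem~\ref{thm:three} comes from a statement in which neither rigidity nor the dimension plays a role.

\begin{thm}\label{thm:general}
Let $f$ be a Laurent polynomial in $n\geq2$ variables whose Newton polytope is Fano. There are a qG deformation of $X_f$, with geometric generic fibre $X(f)$, and Laurent polynomials $f^\circ,f^\bullet$ such that:
\begin{enumerate}[label=(\roman*)]
\item up to extension of the ground field, $X(f)$ depends only on the mutation class of $f$;
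\item both $f^\circ$ and $f^\bullet$ follow $f$;
\item if $f^\circ=f^\bullet$, then $X(f)$ is terminal;
\item if $X(f)$ is terminal, then $\widehat G_{X(f)}=\pi_{f^\circ}$.
\end{enumerate}
In particular, if $f$ is Newton-rigid then $X(f)$ is a terminal Fano variety and $\widehat G_{X(f)}=\pi_f$.
\end{thm}

\begin{cor}\label{cor:finite}
In each dimension, the Newton-rigid Laurent polynomials have only finitely many period sequences.
\end{cor}

A single mutation deforms $X_f$, by a theorem of Ilten \cite{Ilt}. The problem of combining several mutations is studied for Gorenstein toric singularities in \cite{CFP,Fil}, and Gorenstein toric Fano threefolds are smoothed from Minkowski data in \cite{CHP}. Our deformation is a mirror algebra in the sense of Gross--Hacking--Keel \cite{GHK}, defined by naive counts of discs as in Keel--Yu \cite{KY}. The log Calabi--Yau variety behind $f$ need not be affine, so we prove associativity directly, using the factorisation idea of Beilinson--Drinfeld \cite{BD}. Budur \cite{Bud} also constructs mirror algebras from loop spaces.

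The polynomials $f^\circ$ and $f^\bullet$ are algebraic versions of the disc potential of a Lagrangian torus, and we define them with Drinfeld's finite model of the arc space \cite{Dri}. For manifolds, the behaviour of disc potentials under mutation is studied in \cite{PT}, and their relation with quantum periods in \cite{Ton,Man,Joh}. Terminality comes from comparing two such potentials.

\paragraph*{Input of the construction.}
\begin{enumerate}
\item Take a Laurent polynomial $f$ with Fano Newton polytope, and list the irreducible factors of its mutations together with their weights.
\end{enumerate}
\paragraph*{Sketch of the construction.}
\begin{enumerate}\setcounter{enumi}{1}
\item Deform the anticanonical ring of $X_f$, with one parameter for each item of the list (Section~\ref{sec:def}).
\item Count the ways in which an arc of $X_f$ deforms. Counting all deformations gives $f^\bullet$, and counting those that avoid the singularities gives $f^\circ$ (Section~\ref{sec:pot}).
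\item Show that a non-terminal singularity makes the two counts differ (Section~\ref{sec:term}).
\item Degenerate the rational curves of $X(f)$ to compute its quantum period (Section~\ref{sec:per}).
\end{enumerate}

\begin{rem}
We record what is not proved here.
\begin{itemize}
\item In \cite{CKPT} rigidity is defined by a mutation graph, which distinguishes factors with equal Newton polytopes. That notion is expected to be equivalent to the test of \cite{CHK}. We do not prove that it implies Newton-rigidity.
\item We do not exclude $A_{1,2}/4$ points, which are the exception in Sano's $\QQ$-smoothing theorem \cite{San}.
\item We do not identify our varieties with the explicit models of \cite{Heu}, and we make no claim that the correspondence is bijective.
\end{itemize}
\end{rem}

\section{Preliminaries}

\subsection{Laurent polynomials and mutations}

Let $N$ be a lattice of rank $n$ with dual $M$. Write $\TT=\Spec\CC[N]$, with monomials $x^v$, and $T=\Spec\CC[M]$, with monomials $y^m$. A lattice polytope $P\subset N_\QQ$ is \emph{Fano} if its vertices are primitive and $0$ lies in its interior. Put $\varphi(m)=-\min_{v\in P}m(v)$. The anticanonical ring of the toric variety $X_P$ is
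\[R_P=\bigoplus_{l\geq0}\ \bigoplus_{\varphi(m)\leq l}\CC\,y^ms^l,\]
and $\{s=0\}$ is the toric boundary. The classical period $\pi_f$ is the generating series of the constant terms of the powers of $f$.

Let $w\in M$ be primitive, and write $f=\sum f_k$ with $f_k$ of $w$-degree $k$. For non-zero $h\in\CC[w^\perp\cap N]$, we say that $f$ is \emph{$(w,h)$-mutable} if $h^k$ divides $f_{-k}$ for all $k>0$. Its \emph{mutation} is then $\mu_{w,h}f=\sum h^kf_k$. Mutation preserves the constant term and the property of having Fano Newton polytope \cite[Proposition~2]{ACGK}.

A Laurent polynomial is \emph{positive} if its coefficients are non-negative integers and equal $1$ at the vertices of its Newton polytope.

\begin{dfn}\label{dfn:rigid}
\emph{Following} is the largest relation between Laurent polynomials such that, whenever $g$ follows $f$:
\begin{enumerate}[label=(\roman*)]
\item $g$ is positive, has constant term zero, and $\Newt g=\Newt f$;
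\item if $f$ is $(w,h)$-mutable, then $g$ is $(w,h')$-mutable for some positive $h'$ with $\Newt h'=\Newt h$, and $\mu_{w,h'}g$ follows $\mu_{w,h}f$.
\end{enumerate}
We say that $f$ is \emph{Newton-rigid} if $\Newt f$ is Fano and no $g\neq f$ follows $f$.
\end{dfn}

The test of \cite[\S2]{CHK} asks for uniqueness within a larger class: only one mutation step is imposed, and the coefficients of $g$ and $h'$ away from the vertices may be any complex numbers. It therefore implies Newton-rigidity.

\subsection{Multiplicities}

Let $S$ be a Noetherian local $\CC$-algebra, and let $t=(t_1,\dots,t_r)$ generate an ideal primary to the maximal ideal. We write $e(t;S)$ for the Samuel multiplicity if $\dim S=r$, and put $e(t;S)=0$ if $\dim S<r$. It is a sum of positive contributions from the $r$-dimensional components. We use two standard facts \cite[Chapter~7]{Nor}.
\begin{enumerate}[label=(M\arabic*)]
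\item For any coefficient field $\kappa\subset\widehat S$, the number $e(t;S)$ is the rank of the finite $\kappa[[t]]$-module $\widehat S$.
\item We have $e(t',t'';S)=\sum_{\mathfrak q}e(t';S_{\mathfrak q})\,e(t'';S/\mathfrak q)$, where $\mathfrak q$ runs over the minimal primes of $(t')$.
\end{enumerate}
Often $t$ is a regular system of parameters of a base ring, and $S$ is the local ring of a family at a generic point of its special fibre. By (M1), the multiplicity is then unchanged by \'etale maps and residue field extensions. It is multiplicative for fibre products over the base, and equals $1$ for a smooth family.

Some of our schemes are inverse limits of affine space bundles over a scheme of finite type. The subschemes we consider are pulled back from a finite level. The local rings at their generic points are Noetherian, and codimensions and multiplicities can be computed at that level.

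\subsection{Quantum periods}

Let $X$ be a terminal Fano variety, and measure degrees of curves by $-K_X$. The regularised quantum period $\widehat G_X$ is the series with coefficients $1$ and $0$ in degrees $0$ and $1$, and
\[d!\,\langle\psi^{d-2}[\mathrm{pt}]\rangle_{0,1,d}\]
in degree $d\geq2$. If $X$ has quotient singularities, these are orbifold Gromov--Witten invariants. In general we follow He--Sheshmani--Yau \cite{HSY}. We resolve $X$ by blowing up an ideal supported on $\Sing X$, and sum the invariants of the resolution $\widetilde X$ over the classes of degree $d$ orthogonal to all exceptional divisors. The two definitions agree, by \cite{HSY} for threefolds and by Proposition~\ref{pro:GW} in all the cases we need.

\section{Deforming along all mutations}\label{sec:def}

From now on $f$ is any Laurent polynomial whose Newton polytope $P$ is Fano.

\subsection{Labels}

A \emph{label} is a pair $E=(w,g)$, where $w\in M$ is arbitrary and $g\in\CC[w^\perp\cap N]$ is irreducible and taken up to units. A loop $z^wu(z)$ in $\TT$, where $u$ is an arc, \emph{has label $E$} if $g(u(0))=0$. The order of $F=\sum F_k$, graded by $w$, along the generic such loop is
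\[\val_E(F)=\min_k\,(k+\ord_gF_k).\]

\begin{lem}\label{lem:labels}
The $\val_E$ are the valuations of the divisors over $\TT$ along which the invariant volume form has neither a zero nor a pole. The generic loop with label $E$ is the generic arc transverse to the corresponding divisor.
\end{lem}

\begin{proof}
Valuations that vanish on monomials have a centre in the smooth variety $\TT$, and for them the claim is clear. Otherwise the restriction to monomials is $w=lw_0$, with $w_0$ primitive and $l>0$. Consider the toric chart $\Af^1_a\times\TT'$ of $w_0$. In the coordinates $a/g^l$ and $\TT'$, the volume form is still the invariant one and $\val_E$ is the divisor $g=0$.

Conversely, a divisor of log discrepancy $1$ for the smooth pair $(\Af^1\times\TT',\{a=0\})$, centred in the boundary, has a centre $\{a=g=0\}$ of codimension two. It is reached by repeatedly blowing up codimension two centres in the strict transform of $\{a=0\}$, so its valuation is $\val_{(w,g)}$.
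\end{proof}

Let $I$ be the set of labels $E=(w,g)$ with $w\neq0$ and $\val_E(f)\geq0$. For such a label, $g^{\varphi(w)}$ divides the restriction of $f$ to a face of $P$. This bounds $\varphi(w)$, so $I$ is finite. Put
\[A=\CC[[t_E:E\in I]].\]

\subsection{The structure constants}

Let $\mathbf a=(a_1,\dots,a_r)\in M^r$, and let $J$ be a finite set whose elements carry labels $E_j=(w_j,g_j)$. Write $w(J)=\sum w_j$. We consider expressions
\begin{equation}\label{eq:loop}
x(z)=u(z)\prod_{i=1}^r(z-p_i)^{a_i}\prod_{j\in J}(z-q_j)^{w_j},
\end{equation}
where $u$ is a point of $\TT$ with values in the completion of $\CC[z]$ along $\prod(z-p_i)\prod(z-q_j)$. The triples $(p,q,u)$ form a scheme $\cG$, which is an inverse limit of smooth varieties.

Let $Z(\mathbf a;J)\subset\cG$ be the closure of the locus where all the points are distinct and $x$ has label $E_j$ at $q_j$ for every $j$. It is integral of codimension $|J|$. It has the following \emph{factorisation property}: over the locus where the points split into two disjoint groups, $Z(\mathbf a;J)$ is the product of the schemes $Z$ of the two groups. Indeed, the completion is then a product of two rings, and the factors of \eqref{eq:loop} from each group can be absorbed into the function $u$ of the other.

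\begin{lem}\label{lem:proper}
The intersection $Z(\mathbf a;J)\cap\{p=0\}$ has codimension at least $r$ in $Z(\mathbf a;J)$.
\end{lem}

\begin{proof}
Stratify by $J_0=\{j:q_j=0\}$, with complement $J_1$. Near such a stratum we have $Z(\mathbf a;J)=Z(\mathbf a;J_0)\times Z(\varnothing;J_1)$. So the stratum has codimension at least $r+|J_0|+|J_1|$ in $\cG$.
\end{proof}

The locus $\cG_0=\{p=q=0\}$ is irreducible of codimension $r+|J|$. We define
\[\langle\mathbf a\rangle_J=e\bigl(p;\cO_{Z(\mathbf a;J),\cG_0}\bigr),\]
which is zero if $\cG_0\not\subset Z(\mathbf a;J)$. By conservation of number and generic smoothness, this is a count. Take for $u$ a general polynomial map of large degree, and take $p$ general. Then $\langle\mathbf a\rangle_J$ is the number of solutions $q$, with all points distinct, that tend to $0$ with $p$.

Define a product of symbols $\vartheta_m$, $m\in M$, by
\begin{equation}\label{eq:product}
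\vartheta_a\vartheta_b=\sum_J\frac{\langle a,b\rangle_J}{|\Aut J|}\,t^J\,\vartheta_{a+b+w(J)},\qquad t^J=\prod_{j\in J}t_{E_j}.
\end{equation}
The sum is over isomorphism classes of finite sets with labels in $I$.

\begin{pro}\label{pro:ring}
Formula \eqref{eq:product} makes $R=\bigoplus_{l\geq0}\bigoplus_{\varphi(m)\leq l}A\,\vartheta_ms^l$ a flat, finitely generated, commutative graded $A$-algebra with $R/(t)=R_P$.
\end{pro}

\begin{proof}
\emph{The grading.} Since the labels lie in $I$, the function $(z-p_1)^{\varphi(a)}(z-p_2)^{\varphi(b)}f(x(z))$ has no poles at the generic point of $Z(a,b;J)$. This is a closed condition. If $\langle a,b\rangle_J\neq0$ it therefore holds along $\cG_0$, which says that
\[\varphi(a+b+w(J))\leq\varphi(a)+\varphi(b).\]

\emph{The unit.} If $b=0$ and $p_1=0$, the solutions $q$ do not depend on $p_2$, so they cannot tend to $0$ unless $J=\varnothing$. Since $\langle a,b\rangle_\varnothing=1$, the element $\vartheta_0$ is a unit for the product, and $R/(t)=R_P$.

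\emph{Associativity.} We compute $\langle a,b,c\rangle_J$ by (M2), intersecting first with $p_1=p_2$. Let $V$ be a component of $Z(a,b,c;J)\cap\{p_1=p_2\}$. By Lemma~\ref{lem:proper} and translation invariance, $p_3\neq p_1$ at its generic point. Let $J_0$ be the set of $j$ with $q_j=p_1$ there, and let $J_1$ be its complement.

Near this point $Z(a,b,c;J)=Z(a,b;J_0)\times Z(c;J_1)$. By dimension, $V$ is the product of $Z(c;J_1)$ with the whole locus where the points of the first group coincide. Hence $V$ occurs with multiplicity $\langle a,b\rangle_{J_0}$, and it is a copy of $Z(a+b+w(J_0),c;J_1)$. Conversely every $J_0$ with $\langle a,b\rangle_{J_0}\neq0$ gives such a component. Thus
\[\langle a,b,c\rangle_J=\sum_{J=J_0\sqcup J_1}\langle a,b\rangle_{J_0}\,\langle a+b+w(J_0),c\rangle_{J_1}.\]
The right-hand side gives the coefficients of $(\vartheta_a\vartheta_b)\vartheta_c$, and the left-hand side is symmetric in $a,b,c$.

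Finally, each graded piece $R_l$ is free of finite rank, so $R$ is flat. It is finitely generated by Nakayama's lemma.
\end{proof}

Put $\cC=\Spec R$, $\cX=\Proj R$ and $\cD=\{s=0\}\subset\cX$. The ring $R_P$ is Gorenstein with canonical module $R_P(-1)$, hence $\omega_{R/A}\simeq R(-1)$. Since the vertices of $P$ are primitive, $\mathbb G_m$ acts freely in codimension one on the fibres of $\cC$. Thus $\cD$ is an ample $\QQ$-Cartier divisor with $K_{\cX/A}+\cD\sim0$, and $\cX$ is a qG deformation of $X_P$.

We denote the geometric generic fibre by $(X(f),D)$. Being klt and being log canonical are open conditions in such a family, so $X(f)$ is klt and $(X(f),D)$ is log canonical.

\subsection{The curve of one mutation}\label{sec:one}

Suppose that $f$ is $(w,h)$-mutable. A unit factor of $h$ only changes coordinates on $\TT$, so we take $h=\prod h_i^{k_i}$ with the $h_i$ irreducible and pairwise coprime. Put $Q=\Newt h$ and $\psi(m)=\min_Qm$, and define $\psi_i$ in the same way for $h_i$.

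The labels $(lw,h_i)$ with $1\leq l\leq k_i$ belong to $I$; call their parameters $t_{il}$. Let $\Gamma\subset\Spec A$ be the smooth curve on which $t_{il}=\binom{k_i}{l}\tau^l$ and all other parameters vanish. Over $\Gamma$ the family is explicit, and is of the kind found in \cite{Ilt}.

\begin{lem}\label{lem:curve}
Over $\Gamma$ we may identify $\vartheta_m=y^m\pi^{-\psi(m)}$, where $\pi=1+\tau y^w$.
\end{lem}

\begin{proof}
For these labels, $h_i(x(z))$ does not depend on the $q_j$. Besides $p_1$ and $p_2$, it has $d_i=\psi_i(a+b)-\psi_i(a)-\psi_i(b)$ zeros near $0$. For general $u$ they are simple, and different for different $i$. A solution chooses a subset of these zeros and a label for each. So $\vartheta_a\vartheta_b$ equals $\vartheta_{a+b}$ multiplied by
\[\prod_i\Bigl(1+\sum_lt_{il}\,y^{lw}\Bigr)^{d_i}=\pi^{\psi(a+b)-\psi(a)-\psi(b)},\]
where $y^w\vartheta_m=\vartheta_{m+w}$.
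\end{proof}

\begin{pro}\label{pro:invariance}
Let $A',R',\Gamma'$ be attached to $f'=\mu_{w,h}f$ and its mutation $(-w,h)$. The completed local rings of $A$ and $A'$ at the generic points of $\Gamma$ and $\Gamma'$ are residue field extensions of one regular local ring. Over them, $(R,s)$ and $(R',s)$ are pulled back from one graded algebra over that ring. Along $\Gamma$ the identification is $\tau'=1/\tau$, $y'=y$.
\end{pro}

\begin{proof}
Enlarge $I$ to $I^+$ by adding the labels $(0,h_i)$, with parameter equal to $1$, and do the same for $f'$. The map $x\mapsto x\,h(x)^{-w}$ is an automorphism of $\TT\setminus\{h=0\}$ that preserves the volume form and carries $f$ to $f'$. By Lemma~\ref{lem:labels} it induces a bijection $E\mapsto E'$ from $I^+$ to $I'^+$, which sends $(lw,h_i)$ to $((l-k_i)w,h_i)$. It sends the generic loop with exponent $a$ to the one with exponent $a'=a-\psi(a)w$, so $\varphi'(a')=\varphi(a)$.

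Consider a solution counted by $\langle a,b\rangle_J$, and put $c=a+b+w(J)$. Since $u$ is general, $h_i(x(z))$ has orders $\psi_i(a)$, $\psi_i(b)$ and $\val_{E_j}(h_i)$ at the marked points. Its other zeros near $0$ are simple, and different for different $i$. Its total order near $0$ is $\psi_i(c)$. Mark these other zeros too, with the label $(0,h_i)$. This rewrites \eqref{eq:product} as the same sum taken over the sets $J$ with labels in $I^+$ that satisfy
\begin{equation}\label{eq:complete}
\psi_i(a)+\psi_i(b)+\sum_{j\in J}\val_{E_j}(h_i)=\psi_i(c)\qquad\text{for all }i.
\end{equation}

Fix such a $J$. On $Z(a,b;J)$ we have
\[h(x(z))=U(z)\,(z-p_1)^{\psi(a)}(z-p_2)^{\psi(b)}\prod_j(z-q_j)^{\val_{E_j}(h)},\]
where $U$ has no poles, because this is true at the generic point. By \eqref{eq:complete}, $U$ is a unit at the generic point of $\cG_0$, if that point lies on $Z(a,b;J)$. Where $U$ is a unit, $u\mapsto uU^{-w}$ maps $Z(a,b;J)$ to $Z(a',b';J')$, and the opposite mutation gives the inverse. This isomorphism preserves $p$ and $q$, and it is birational on $\cG_0$. Hence $\langle a,b\rangle_J=\langle a',b'\rangle_{J'}$. Also $a'+b'+w(J')=c'$.

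Once $a,b,c$ and the exponents of the other parameters are fixed, \eqref{eq:complete} bounds the exponents of the $t_{il}$. So $R$ is defined over the ring of power series in the other parameters with coefficients in $\CC[t_{il}]$, and likewise for $R'$. Invert $\lambda_i=t_{ik_i}$ and its counterpart, and complete in the other parameters. The two rings are then identified by
\[t'_{E'}=t_E\prod_i\lambda_i^{-\val_E(h_i)}.\]
By \eqref{eq:complete}, the rule $\vartheta'_{a'}=\prod_i\lambda_i^{\psi_i(a)}\vartheta_a$ identifies the products. Along $\Gamma$ it reads $\tau'=1/\tau$ and $\vartheta'_{a'}=\tau^{\psi(a)}\vartheta_a$, which is $y'=y$.
\end{proof}

\section{Two Laurent polynomials from the deformation}\label{sec:pot}

\subsection{A finite model for arcs}

Let $\cC^\circ\subset\cC$ be the $\mathbb G_m$-bundle over the smooth locus of $\cX\to\Spec A$. Choose a basis $m_1,\dots,m_n$ of $M$ and a large $k_0$. Put $\eta_i=\vartheta_{m_i}s^{k_0}$ and $\rho=s\eta_1\cdots\eta_n$. Complete $s,\eta$ to a set of generators of $R$ by further elements $\zeta_j$ of the form $\vartheta_ms^l$.

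In $R_P$, the product of $\zeta_j$ with a large power of $\rho$ is a monomial in $s,\eta$. By flatness these relations lift to relations $\Phi_j(s,\eta,\zeta)$ of $R$. Modulo $t$, the kernel of $A[s,\eta,\zeta]/(\Phi)\to R$ is killed by a power of $\rho$. By the determinant trick, the kernel itself is killed by some $\delta_1$ congruent to a power of $\rho$ modulo $t$. Put
\[\delta=\rho\,\delta_1\det(\partial\Phi/\partial\zeta),\qquad\Theta=\rho\,\delta_1\operatorname{adj}(\partial\Phi/\partial\zeta).\]
Then $\delta$ is congruent to a power of $\rho$ modulo $t$. On $\{\delta\neq0\}$ the map $(s,\eta)\colon\cC\to\Af^{n+1}_A$ is \'etale, and this set lies in $\cC^\circ$.

For an $A$-algebra $B$, let $\cA_d(B)$ be the set of pairs $(\Delta,\gamma)$ as follows. The polynomial $\Delta\in B[z]$ is monic of degree $d$, and $\gamma$ is an $A$-homomorphism from $R$ to the $\Delta$-adic completion of $B[z]$ such that
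\[\gamma(s)=z,\qquad\gamma(\delta)=\Delta\cdot\text{unit}.\]
A geometric point of $\cA_d$ is thus a collection of arcs in a fibre of $\cC$, one at each root of $\Delta$. The next lemma is Drinfeld's argument \cite{Dri}.

\begin{lem}\label{lem:model}
We have $\cA_d\simeq\cJ_d\times\Af^\infty$. Here $\cJ_d$ is of finite type over $A$ and records $\Delta$, $\eta\bmod\Delta^3$ and $\zeta\bmod\Delta^2$, while $\Af^\infty$ records the rest of $\eta$.
\end{lem}

\begin{proof}
Since $\Delta$ is not a zero divisor, $\gamma$ is the same as a solution of $\Phi=0$ with $\delta=\Delta\cdot$unit. Let $\cJ_d$ parametrise triples $(\Delta,\eta^0,\zeta^0)$, with $\deg\eta^0<3d$ and $\deg\zeta^0<2d$, such that
\[\delta\equiv\Delta\cdot\text{unit}\pmod{\Delta^2},\qquad\Theta\Phi\equiv0\pmod{\Delta^3}.\]
By Taylor's formula the truncation of a solution lies in $\cJ_d$. Conversely, take any $\eta\equiv\eta^0$ modulo $\Delta^3$ and put $\zeta=\zeta^0+\Delta^2\theta$. Multiply the equation $\Phi=0$ by $\Theta(\eta,\zeta^0)$ and divide by $\delta(\eta,\zeta^0)\Delta^2$. It becomes $\theta=\theta_0+\Delta H(\theta)$ with $H$ polynomial, and this has a unique solution.
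\end{proof}

We use three properties of $\cA_d$.
\begin{enumerate}[label=(A\arabic*)]
\item By Weierstrass preparation, deforming a point of $\cA_d$ over a complete local ring is the same as deforming each of its arcs subject to $s=z$. In particular the completed local rings do not depend on $\delta$.
\item Multiplication of coprime monic polynomials is \'etale. So $\cA_d$ is \'etale locally the fibre product over $A$ of the corresponding schemes for the separate roots of $\Delta$.
\item Call a point \emph{clean} if all its arcs lie in $\cC^\circ$. This is an open condition on $\cJ_d$. By (A1), $\cJ_d$ is smooth over $A$ at clean points, since $s$ is a submersion along an arc of $\cC^\circ$ with $s=z$.
\end{enumerate}

Let $\omega$ be a generic point of the fibre of $\cA_d$ over a prime $\mathfrak p$ of $A$. We write $e^\bullet(\omega)$ for the multiplicity of $\cA_d$ at $\omega$ with respect to regular parameters of $A_{\mathfrak p}$. We write $e^\circ(\omega)$ for the same multiplicity of the closure of the clean locus. Below, $*$ stands for either $\bullet$ or $\circ$.

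Cleanness is tested arc by arc. So (A2) and (M1) show that $e^*(\omega)$ is the product of the multiplicities of the separate arcs of $\omega$. By (A3) a clean arc contributes $1$.

\subsection{The potentials}

In the special fibre of $\cC$, the set $\{s\neq0\}$ is a torus on which $\delta$ is invertible. A point of the special fibre of $\cA_d$ is therefore a single arc at $z=0$. It has the form $y=z^vu(z)$, where $v\in P\cap N$ and $u$ is an arc in $T$.

For fixed $v$ these arcs form an irreducible set. It is closed, because orders of vanishing can only increase under specialisation, and $m(v')\geq m(v)$ for all $m$ forces $v'=v$. Let $\omega_v$ be its generic point and $\Sigma_v$ its image in $\cJ_d$, where $d$ is the order of $\delta$ on these arcs. We define
\[W^*=\sum_{v\in P\cap N}c^*_v\,x^v,\qquad c_v^*=e^*(\omega_v),\qquad f^*=W^*-c_0^*.\]
If $v$ is a vertex, then $\omega_v$ passes through the generic point of a toric divisor of $X_P$ and is clean. So $f^*$ is positive with Newton polytope $P$.

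\begin{pro}\label{pro:follow}
If $f'=\mu_{w,h}f$, there is a positive $h^*$ with $\Newt h^*=\Newt h$ such that $(f')^*=\mu_{w,h^*}f^*$. Consequently $f^\circ$ and $f^\bullet$ follow $f$.
\end{pro}

\begin{proof}
We use the notation of Section~\ref{sec:one}, and put $k(v)=\max(0,-w(v))$. Fix $v\in P\cap N$ and write $k=k(v)$. Let $S$ be the local ring at $\omega_v$. Its residue field $\kappa$ is freely generated by the coefficients of the generic arc $u$. Choose parameters $(t',\tau)$ of $A$ such that $t'$ cuts out $\Gamma$. By (M2),
\begin{equation}\label{eq:twostep}
c_v^*=\sum_{\mathfrak q}e^*(\mathfrak q)\,e(\tau;S/\mathfrak q),
\end{equation}
where $\mathfrak q$ runs over the one-dimensional components of $S/(t')$.

\emph{Step 1: the branches over $\Gamma$.} Let $O$ be the ring of integers of a finite extension of $\kappa((\tau))$. By (A1), an $O$-point of $S/(t')$ is a homomorphism $R/(t')\to O[[z]]$ that sends $s$ to $z$ and reduces to $z^vu$. We call it a \emph{disc}.

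The functions $y^{\pm w}=\vartheta_{\pm w}$ have poles only along $z=0$, so $y^w$ is $z^{w(v)}$ times a unit. Hence $z^k\pi$ is a unit times $\prod_{j=1}^k(z-q_j)$, after enlarging $O$. The $q_j$ are distinct and non-zero, since for $k>0$ we have $z^k\pi=z^k+\tau\cdot$unit. By Lemma~\ref{lem:curve} each $y^m$ is a unit away from $0$ and the $q_j$. As $O[[z]]$ is factorial,
\[y=z^{v_0}\prod_{j=1}^k(z-q_j)^{\nu_j}\,\tilde u(z),\qquad\tilde u\in T(O[[z]]),\qquad v_0+\sum\nu_j=v.\]
The elements $\vartheta_ms^l$ of $R$ are regular at $q_j$ exactly when $m(\nu_j)\geq\psi(m)$ for all $m$. They are regular at $0$ exactly when $m(v_0)+k\psi(m)+\varphi(m)\geq0$ for all $m$. These conditions say that
\begin{equation}\label{eq:types}
\nu_j\in Q\cap N,\qquad v_0+kQ\subset P.
\end{equation}
In particular $w(v_0)=w(v)$, and the $q_j$ depend only on $\tilde u$. Conversely, any such data with $\tilde u$ lifting $u$ define a disc.

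On the normalisation of each branch of $S/\mathfrak q$, the coefficients of $\tilde u$ generate a lift of $\kappa$. So by (M1), $e(\tau;S/\mathfrak q)$ is the number of discs lying over $\mathfrak q$, with values in a fixed algebraic closure of $\kappa((\tau))$, that have $\tilde u=u$. Thus \eqref{eq:twostep} is a sum over the tuples $(v_0,\nu_1,\dots,\nu_k)$ that satisfy \eqref{eq:types} and add up to $v$. Each tuple is weighted by the number $e^*(\mathfrak q)$ of its disc.

\emph{Step 2: the weights.} Over $K=\CC((\tau))$, the point $\mathfrak q$ consists of the germs of the disc at the roots of $\Delta$. They are of three kinds.
\begin{itemize}
\item The germ at $0$ has \emph{type $v_0$}: $y=z^{v_0}\cdot$unit and $\pi=z^{-k(v_0)}\cdot$unit.
\item The germ at $q_j$ has \emph{interior type $\nu_j$}: it lies at a point $q\neq0$ where $\pi$ has a simple zero, and $y=(z-q)^{\nu_j}\cdot$unit.
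\item At any other root, $s$, $\pi$ and $y$ are units, so the germ is clean.
\end{itemize}
The arcs of a given type are parametrised by an open subset of an infinite-dimensional affine space over $K$. For interior types this uses that $w$ is primitive. So every arc deforms to the generic arc of its type, and by (A1) this deformation is a generisation in $\cA_d\otimes K$.

But $\mathfrak q$ is a generic point of $\cA_d\otimes K$. By (A2), each of its germs of the first two kinds therefore defines the same point as the generic arc of its type. Its multiplicity depends only on the type; call it $\alpha(v_0)$ or $\beta(\nu)$ respectively. If $\delta$ does not vanish at $q_j$, then the generic arc of interior type $\nu_j$ is clean and the factor is $\beta(\nu_j)=1$.

We conclude that $e^*(\mathfrak q)=\alpha(v_0)\prod_j\beta(\nu_j)$, that is,
\begin{equation}\label{eq:W}
W^*=\sum_{v_0}\alpha(v_0)\,x^{v_0}\,(h^*)^{k(v_0)},\qquad h^*=\sum_{\nu\in Q\cap N}\beta(\nu)\,x^\nu.
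\end{equation}
By Lemma~\ref{lem:curve}, $(\cX\setminus\cD)_K$ is the open subset $\pi\neq1$ of the affine toric variety of the cone over $Q\subset w^\perp$. If $\nu$ is a vertex of $Q$, the generic arc of interior type $\nu$ passes through the generic point of a toric divisor. It is then clean and $\beta(\nu)=1$. So $h^*$ is positive with Newton polytope $Q$.

\emph{Step 3: the mutation.} Apply the same argument to $f'$ and $(-w,h)$. By Proposition~\ref{pro:invariance} and (A1), the types and their multiplicities are the same. The only change in \eqref{eq:W} is that $k(v_0)$ becomes $\max(0,w(v_0))=k(v_0)+w(v_0)$. So the potential of $f'$ is $\mu_{w,h^*}W^*$. The two constant terms agree, and we may remove them.
\end{proof}

\section{Terminal singularities}\label{sec:term}

\begin{pro}\label{pro:terminal}
If $X(f)$ is not terminal, then $c_v^\bullet>c_v^\circ$ for some $v\neq0$.
\end{pro}

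\begin{proof}
Let $\Bbbk$ be an algebraically closed field containing elements $b_E$, $E\in I$, that are algebraically independent over $\CC$. Embed $A$ in $O=\Bbbk[[\sigma]]$ by $t_E\mapsto b_E\sigma$. After a finite extension of $O$, there is a horizontal exceptional divisor $\cE$ over $\cX_O$ with log discrepancy $a\leq1$. Its centre lies outside the smooth locus of $\cX_O\to\Spec O$.

We use inversion of adjunction \cite[5.50, 5.51]{KM}, and the extraction of a divisor of log discrepancy at most $1$ from a klt variety \cite[Corollary~1.4.3]{BCHM}. Their proofs apply over $O$, because relative Kawamata--Viehweg vanishing and the relative minimal model program hold there \cite{Mur,LM}. Thus $(\cX_O,X_P)$ is plt, and there is a projective birational morphism $\mu\colon\cY\to\cX_O$ whose only exceptional divisor is $\cE$. Writing $Y_0$ for the special fibre, we have
\[K_\cY+(1-a)\cE+Y_0=\mu^*(K_{\cX_O}+X_P).\]
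This pair is plt, so $Y_0$ is normal. It is birational to $X_P$.

Let $G$ be a component of $\cE\cap Y_0$. At its generic point $\cY$ is smooth over $O$. By adjunction, $G$ has log discrepancy at most $1$ over $X_P$. Its centre lies in $\Sing X_P$, and hence in the toric boundary. So its log discrepancy for the toric pair is less than $1$. That number is a non-negative integer, so it is $0$. Therefore $G$ is the toric divisor of a primitive vector $v$, and the bound on its log discrepancy over $X_P$ says that $v\in P$.

Write $\mu^*(K_{\cX_O}+\cD)=K_\cY+H$. The divisor $H$ is integral, and $H\geq\mu^*\cD$ because $a\leq1$. Near the generic point of $G$ it restricts to $G$ on $Y_0$. Choose \'etale coordinates on $\cY$ over $O$ at this point, the first of which is an equation of $H$.

The generic arc $z^vu$, over $\kappa=\Bbbk(u)$, is transverse to $G$. Keeping its coordinates constant in $\sigma$, we lift it to $\tilde\gamma\colon\Spec\kappa[[\sigma,z]]\to\cY$ with $\tilde\gamma^*H=\{z=0\}$. Since $H\geq\mu^*\cD$, the rule
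\[g\longmapsto z^l\,\tilde\gamma^*(g/s^l),\qquad g\in R_l,\]
defines a homomorphism $R\to\kappa[[\sigma,z]]$. It is a deformation of $\omega_v$. The divisor $\tilde\gamma^*\cE$ is non-empty and does not contain $\{\sigma=0\}$. So for $\sigma\neq0$ the deformed arc meets $\cE$, and is not clean.

We have found a non-clean point in the generic fibre of $\cJ_d\otimes O$ that specialises to the generic point of $\Sigma_v\otimes\Bbbk$. Let $V$ be the closure of its image in $\cJ_d$. Then $V$ has no clean points, contains $\Sigma_v$, and dominates $\Spec A$ with generic fibre of dimension at least $\dim\Sigma_v$. By the dimension formula, its local ring along $\Sigma_v$ has dimension at least $\dim A$. So $V$ is a component that contributes to $c_v^\bullet$ and not to $c^\circ_v$.
\end{proof}

\begin{exa}
Let $P$ have vertices $(1,0,0)$, $(0,1,0)$, $(0,0,1)$ and $(-1,-1,-3)$, so that $X_P=\PP(1,1,1,3)$. The point $\frac13(1,1,1)$ is rigid, so it survives in $X(f)$. The proof above takes $v=(0,0,-1)$, and $f^\circ$ and $f^\bullet$ differ in the coefficient of $x^v$. Hence no polynomial with Newton polytope $P$ is Newton-rigid.
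\end{exa}

\section{The quantum period}\label{sec:per}

\subsection{Counting rational curves}

Let $X$ be a terminal Fano variety, and let $D\in|{-K_X}|$ be such that $(X,D)$ is log canonical. Fix $d$ and a general point $x\in X$.

A map $\gamma\colon\PP^1\to X$ of degree $d_0\leq d$ with $\gamma(\infty)=x$ lifts to a free curve $\tilde\gamma$ on $\widetilde X$. These lifts form finitely many smooth families. Since all discrepancies are positive, the dimension of such a family is
\begin{equation}\label{eq:dim}
-K_{\widetilde X}\cdot\tilde\gamma\leq d_0,\qquad\text{with equality if and only if $\gamma$ avoids $\Sing X$.}
\end{equation}
A non-constant free curve has anticanonical degree at least $2$. So $x$ does not lie on the closed set $\mathsf B$ formed by $\Sing X$ and the rational curves of degree less than $2$.

\begin{lem}\label{lem:curves}
Let $p_1,\dots,p_d\in\Af^1$ be general, and suppose that $\gamma(\infty)=x$ and $\gamma^*D\leq\sum p_j$. Then $\gamma$ avoids $\Sing X$, the divisor $\gamma^*D$ is the sum of some of the $p_j$, and the other $p_j$ map outside $\mathsf B$. The maps with $\gamma^*D=\sum p_j$ form a finite reduced scheme.
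\end{lem}

\begin{proof}
Suppose that $\gamma^*D$ is supported at $k$ of the points, so $d_0\leq k$. These points are general, so $\gamma$ moves in a family of dimension at least $k$. By \eqref{eq:dim}, the dimension is $d_0=k$ and $\gamma$ avoids $\Sing X$. The map $\gamma\mapsto\gamma^*D$ is then generically finite, and it is \'etale over a general divisor. The remaining $p_j$ are general points of $\PP^1$ for this $\gamma$, so they map outside $\mathsf B$.
\end{proof}

Let $\sN_d$ be the number of maps with $\gamma(\infty)=x$ and $\gamma^*D=\sum p_j$. Note that $\sN_1=0$. For related statements when $D$ avoids the singularities, see \cite{Man,Joh}.

\begin{pro}\label{pro:GW}
For $d\geq2$ we have $\sN_d=d!\,\langle\psi^{d-2}[\mathrm{pt}]\rangle_{0,1,d}$, computed on $\widetilde X$ or, if $X$ has quotient singularities, on the orbifold. The number $\sN_d$ is constant in connected qG families of such pairs $(X,D)$.
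\end{pro}

\begin{proof}
Let $\cM$ be the relevant space of genus zero stable maps of degree $d$ that send the marking $\infty$ to $x$. It has virtual dimension $d-2$. Given a stable map, let $C_0$ be the component containing $\infty$. On $C_0\setminus\infty\simeq\Af^1$, take the pull-back of $D$ and add the attaching point of each tree, weighted by the degree of the tree. If $\ell D$ is very ample, then $\ell$ times this divisor is defined by a monic polynomial of degree $\ell d$. The polynomial varies algebraically: this is Givental's morphism from stable maps to quasi-maps \cite{Giv}.

The polynomial has at least two distinct roots. If $C_0$ is contracted, this follows from stability. Otherwise it holds because a resolution of $X\setminus D$ carries a non-zero top form with logarithmic poles, and so is not covered by images of $\Af^1$. Translate so that the roots add up to $0$. The coefficients then define a morphism
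\[\Psi\colon\cM\to\PP(2,3,\dots,\ell d)\]
to a weighted projective stack, and $\Psi^*\cO(1)$ is the cotangent line at $\infty$.

Only finitely many points of $C_0$ map to $\mathsf B$, and a tree attached at any other point has degree at least $2$. Together with \eqref{eq:dim}, this shows that the stable maps which are reducible or meet $\Sing X$ have image under $\Psi$ of dimension less than $d-2$. The rest of $\cM$ is unobstructed. It maps with degree $\sN_d$ to the substack $\PP(2,\dots,d)$ of $\ell$-th powers. Hence
\[\Psi_*[\cM]^{\mathrm{vir}}=\sN_d\,[\PP(2,\dots,d)].\]
The degree of $\cO(1)$ on this substack is $1/d!$, which proves the formula.

In a family, apply the same construction to stable maps to the fibres themselves. The fibre of $\Psi$ over a general point of $\PP(2,\dots,d)$ is proper over the base. It is \'etale over the base by the dimension bound and Lemma~\ref{lem:curves}. So $\sN_d$ is locally constant.
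\end{proof}

\subsection{Degenerating the curves}

\begin{pro}\label{pro:period}
If $X(f)$ is terminal, then $\sN_d$ is the constant term of $(W^\circ)^d$ for all $d\geq1$.
\end{pro}

\begin{proof}
Extend scalars to $\kappa[[t]]$, where $\kappa$ is algebraically closed and contains algebraically independent elements $p_1,\dots,p_d,\xi_1,\dots,\xi_n$. The functions $\eta_i/s^{k_0}$ are \'etale coordinates on $\cX\setminus\cD$ along the special fibre $T$. Setting them equal to the $\xi_i$ defines a section $\mathbf x$, which gives a generic point of $X(f)$.

Let $\cQ$ be the scheme of homomorphisms from $R$ to polynomials in $z$ with the following properties. The element $s$ maps to $\prod(z-p_j)$. Each $g\in R_l$ maps to a polynomial of degree at most $ld$, whose coefficient of $z^{ld}$ is $(g/s^l)(\mathbf x)$.

The scheme $\cQ$ is finite over $\kappa[[t]]$. To see this, let $p$ vary. Rescaling $z$ then grades the coordinate ring positively, and the only point over $t=p=0$ is the constant curve $y=\xi$. So Nakayama's lemma applies. The points of the special fibre of $\cQ$ are the curves
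\[y=\xi\prod_j(z-p_j)^{v_j},\qquad v_j\in P\cap N,\qquad\sum_jv_j=0.\]
It suffices to show that exactly $\prod_jc^\circ_{v_j}$ of the $\sN_d$ curves specialise to this point.

\emph{Step 1: equations for $\cQ$.} Using $s$ as the local coordinate at $p_j$, the germ of our curve defines a point of $\Sigma_{v_j}\subset\cJ_{d_j}$. Let $\mathbf A$ be the affine space of $n$-tuples $\eta$ of polynomials of degree $k_0d$ with leading coefficients $\xi_i$. On an \'etale neighbourhood of our point in $\mathbf A\times\prod_j\cJ_{d_j}$, impose that $\eta$ agrees modulo $\Delta_j^3$ with the tuple recorded by $\cJ_{d_j}$. This is a system $\mathbf E$ of $3n\sum d_j$ equations.

These equations cut out the completion of $\cQ$. Indeed, over an Artin ring, $\eta$ determines a unique map from $\PP^1\setminus\{p_j\}$ to $\cX\setminus\cD$, by \'etaleness. By Lemma~\ref{lem:model}, a solution of $\mathbf E$ determines an arc at each $p_j$ with the same $\eta$. The two agree on the punctured discs, again by \'etaleness.

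Let $\Lambda$ be the local ring at our point of the closure of the clean locus in this neighbourhood. We compute $e(t,\mathbf E;\Lambda)$ by (M2) in both orders.

\emph{Step 2: first $t$, then $\mathbf E$.} Near our point, the reduced special fibre of the ambient space is $\mathbf A\times\prod\Sigma_{v_j}$. The scheme $\Sigma_{v_j}$ is the space of truncated series $\eta_i$ of exact order $k_0+m_i(v_j)$; these determine the truncation of $\zeta$. For each $i$ the orders add up over $j$ to $k_0d$. So $\mathbf E$ becomes a square linear system with a unique solution, and it is a regular system of parameters there. Hence
\[e(t,\mathbf E;\Lambda)=\prod_jc^\circ_{v_j}.\]

\emph{Step 3: first $\mathbf E$, then $t$.} Now the multiplicity is a weighted count of the geometric points of the generic fibre of $\cQ$ that specialise to our point and lie in the closure of the clean locus. Any geometric point of the generic fibre defines a map $\gamma$ as in Lemma~\ref{lem:curves}. So either it is clean and is one of the $\sN_d$ curves, or its arc at some $p_j$ passes through the vertex of $\cC$ while $\gamma(p_j)\notin D\cup\mathsf B$.

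A point of the second kind is not a limit of clean points. Otherwise its arc at $p_j$ would deform, with a parameter $\sigma$, to arcs that avoid the vertex. In the ring of power series in $\sigma$ and $s$, the ideal generated by $R_\ell$ would then be primary to the maximal ideal, and would restrict to $(s^\ell)$ on $\sigma=0$. Blowing it up would give a connected union of rational curves through $\gamma(p_j)$ of total degree $1$. This contradicts $\gamma(p_j)\notin\mathsf B$.

It remains to see that a clean point has weight $1$. There the ambient space is smooth by (A3), and $\mathbf E$ cuts out a reduced point by Lemma~\ref{lem:curves}. So we need only check that the relative dimension of the ambient space is $3n\sum d_j$.

Let $\mathsf j\in R$ be the Jacobian of $(s,\eta)$ with respect to a generator of $\omega_{R/A}$. First order deformations of clean arcs inject into those of $\eta$, and the length of the cokernel is the number of zeros of $\mathsf j$ along the arcs. The generator can be chosen so that $\mathsf j\equiv\eta_1\cdots\eta_n$ modulo $t$. By Weierstrass preparation and Lemma~\ref{lem:model}, the relative dimension of $\cJ_{d_j}$ at our clean point is therefore
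\[3nd_j-\sum_i\bigl(k_0+m_i(v_j)\bigr).\]
The subtracted terms add up over $j$ to $nk_0d=\dim\mathbf A$, as required.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The deformation is given by Proposition~\ref{pro:ring}. Parts (i), (ii) and (iii) are Propositions~\ref{pro:invariance}, \ref{pro:follow} and~\ref{pro:terminal}. If $X(f)$ is terminal, then Proposition~\ref{pro:period} gives $c_0^\circ=\sN_1=0$, so $W^\circ=f^\circ$. Part (iv) follows from Propositions~\ref{pro:GW} and~\ref{pro:period}. If $f$ is Newton-rigid, then $f^\circ=f=f^\bullet$ by (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
The family $(\cX,\cD)$ descends to a finitely generated subring of $A$. This gives a qG family over an irreducible complex variety, with $X_f$ as one fibre. By Theorem~\ref{thm:general} and Proposition~\ref{pro:GW}, its general fibre $X_1$ is terminal and has regularised quantum period $\pi_f$. The deformation class of $X_1$ depends only on the mutation class of $f$.

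By \cite[Theorem~1.1]{San}, every terminal Fano threefold deforms to one with only quotient and $A_{1,2}/4$ singularities. Let $X$ be such a deformation of $X_1$. It is $\QQ$-factorial, because the singularity $x^2+y^2+z^3+u^2=0$ is factorial. Deformations of terminal threefolds are $\QQ$-Gorenstein. By Kawamata--Viehweg vanishing the anticanonical ring and the divisor $D$ deform too, so $\widehat G_X=\widehat G_{X_1}$ by Proposition~\ref{pro:GW}.

All these anticanonical rings are parametrised by a multigraded Hilbert scheme, which is of finite type \cite{HS}. Take an irreducible component that contains the deformation from $X_1$ to $X$. Since $X_1$ is general in our family, this component contains the whole family, and in particular $X_f$. An open subset of it is the required base.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Terminal Fano varieties of fixed dimension form a bounded family \cite{Bir}. So the log canonical pairs $(X,D)$, with $X$ terminal Fano and $D\in|{-K_X}|$, fall into finitely many connected qG families. Now apply Proposition~\ref{pro:GW} and Theorem~\ref{thm:general}.
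\end{proof}

\end{document}
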